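# The symmetric and alternating groups are efficient

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every n ≥ 4 we give presentations of S_n and A_n with two generators and three relations. Both numbers are the smallest possible. We also present every braid group B_n, n ≥ 4, with two generators and three relations. Finally, we show that the universal central extension of every simple alternating group has a profinite presentation with two generators and two relations. This is the profinite form of Wilson's conjecture for these groups.

## 1. Introduction

How small can a classifying space for the symmetric group be? Day and Nakamura [DN] construct a 3-skeleton of a K(S_n,1) in order to compute second cohomology with twisted coefficients. It has n−1 one-cells and n(n−1)/2 two-cells. We determine the minimum possible numbers of cells in these two dimensions.

If a finite group G has a presentation with d generators and r relations, then r−d is at least the minimal number of generators of the Schur multiplier H₂(G;ℤ). The group is *efficient* if some presentation attains this bound. For n ≥ 4 the groups S_n and A_n are not cyclic, and their multipliers are nontrivial and cyclic. So every presentation of either group has d ≥ 2 and r ≥ d+1.

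### Previous results

In the classical presentations of S_n and A_n the number of relations grows with n; see [M, CM]. Presentations with a bounded number of relations were found by Guralnick, Kantor, Kassabov and Lubotzky [GKKL1] and by Bray, Conder, Leedham-Green and O'Brien [BCLO]. To my knowledge, the best previous results are the following.

* For n ≥ 5, both groups have presentations with 3 generators and 7 relations, and with 2 generators and 8 relations. Two generators and 4 relations suffice when n−2 is a prime in certain congruence classes [GKKL3]; see also [H].
* For all n, both groups have *profinite* presentations with 2 generators and 4 relations [GKKL2].
* Infinitely many alternating groups, symmetric groups and double covers have profinite presentations attaining the multiplier bound [GKKL4].
* Efficiency itself was known only in small degrees, largely by computer [CHRR1, CHRR2].

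Efficiency of the alternating groups is stated as a goal in [GKKL3, §1]. The known infinite family of efficient nonabelian simple groups recorded there is PSL(2,p). Wilson [W] conjectured that the universal central extension of every nonabelian finite simple group has a presentation with two generators and two relations.

### New results

Permutations act on the right. We write g^h = h⁻¹gh and **[g,h] = ghg⁻¹h⁻¹**. Given elements t, c of any group, define

$$t_1=t,\qquad c_1=c,\qquad t_{i+1}=t_i^{\,c_i},\qquad c_{i+1}=c_i\,t_i^{-1},$$

$$u_i=[t_i,t_{i+2}],\qquad \rho_m=u_2u_3\cdots u_{m-3}\,c_m\quad(m\ge4).$$

In particular ρ₄ = c₄.

**Theorem A.** *For every n ≥ 4, the groups S_n and A_n have presentations with two generators and three relations. In particular they are efficient.*

*(i) For n ≥ 5,*
$$S_n\cong\langle\, t,c \mid t^{c_3}=t^{-1},\ \ u_1=1,\ \ \rho_n=1\,\rangle .$$

*(ii) For n ≥ 6,*
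$$A_n\cong\langle\, x,c \mid a^2=x^3,\ \ y=(x^{-2})^{axa},\ \ u_1\rho_{n-2}=1\,\rangle ,$$
*where*
$$\varepsilon=(-1)^{n-1},\qquad y=(x^\varepsilon)^c,\qquad z=(y^\varepsilon)^c,\qquad a=zy,\qquad t=x^{-1}yx^{-1}.$$

The remaining groups A₄, S₄, A₅ have the classical presentations ⟨a,b | a², b³, (ab)^k⟩ with k = 3, 4, 5.

It follows that, for n ≥ 4, each of S_n and A_n has a classifying space with 1, 2 and 3 cells in dimensions 0, 1 and 2. None of these numbers can be lowered.

**Theorem B.** *For n ≥ 4, the braid group has the presentation*
$$B_n\cong\langle\, t,c\mid t^{c_3}=t,\ \ u_1=1,\ \ \rho_n=1\,\rangle .$$

For comparison, Artin's two-generator presentation [A] has ⌊n/2⌋ relations.

**Theorem C.** *For every n ≥ 5, the universal central extension of A_n has a profinite presentation with two generators and two relations.*

We do not prove the discrete form of Wilson's conjecture. We also make no attempt to minimize length. Our third relator is defined by O(n) recursive steps but is long when written out, whereas the presentations of [GKKL3] have bit-length O(log n).

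The main idea is that the single relation ρ_m = 1 forces its factors to be trivial one at a time. Once u₁, …, u_i are trivial, t_i commutes with every factor after u_{i+1}. It therefore commutes with u_{i+1}, and this forces u_{i+1} = 1. The other two relations are chosen to start this process.

## 2. The propagation lemma and the braid groups

Put K_i = ⟨t_i, c_i⟩, so that K₁ ≥ K₂ ≥ ⋯. Since $c_{i+2}=c_it_i^{-1}t_{i+1}^{-1}$, we have

$$t_i^{\,c_{i+2}}=t_{i+1}t_it_{i+1}t_i^{-1}t_{i+1}^{-1}.\tag{1}$$

Thus t_i commutes with c_{i+2} if and only if t_i and t_{i+1} satisfy the braid relation $t_it_{i+1}t_i=t_{i+1}t_it_{i+1}$.

**Lemma 1.** *Let i ≥ 1. Suppose that t₁ commutes with c₃ and that u₁ = ⋯ = u_i = 1. Then:*

*(a) t_j commutes with c_{j+2} for all j ≤ i+1;*

*(b) t_j centralizes K_{j+2} for all j ≤ i;*

*(c) if t_i commutes with u_{i+1}, then u_{i+1} = 1.*

*Proof.* Let j ≤ i. Since c_j = c_{j+1}t_j and u_j = 1,
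$$t_{j+1}^{\,c_j}=t_{j+2}^{\,t_j}=t_{j+2}.$$
So conjugation by c_j takes the pair (t_j, t_{j+1}) to (t_{j+1}, t_{j+2}). The braid relation passes from each pair to the next, and (1) gives (a). Part (b) follows from (a) and u_j = 1.

For (c), note that t_i commutes with t_{i+3} by (b). If it also commutes with u_{i+1}, then it commutes with
$$u_{i+1}t_{i+3}=t_{i+1}t_{i+3}t_{i+1}^{-1}.$$
Hence t_{i+3} commutes with
$$t_{i+1}^{-1}t_it_{i+1}=t_it_{i+1}t_i^{-1}.$$
Since t_{i+3} commutes with t_i, it commutes with t_{i+1}. ∎

**Proposition 2.** *Let m ≥ 4. Suppose that t₁ commutes with c₃ and that u₁ = ρ_m = 1. Then t₁, …, t_{m−1} satisfy Artin's relations for B_m, and c = t_{m−1}⋯t₁.*

*Proof.* Suppose u₁ = ⋯ = u_i = 1, where 1 ≤ i ≤ m−4. The relation ρ_m = 1 gives
$$u_{i+1}^{-1}=u_{i+2}\cdots u_{m-3}\,c_m\in K_{i+2}.$$
By Lemma 1(b) and (c), u_{i+1} = 1. By induction u₁ = ⋯ = u_{m−3} = 1, and then c_m = 1. The last equation says that c = t_{m−1}⋯t₁. Parts (a) and (b) of Lemma 1, with i = m−3, give all the braid relations and all the commuting relations. ∎

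*Proof of Theorem B.* Let G be the presented group. In B_n, take t = σ₁ and c = σ_{n−1}⋯σ₁. Then t_i = σ_i and c_i = σ_{n−1}⋯σ_i for i ≤ n−1, and c_n = 1. The three relations hold, so we get a homomorphism G → B_n. By Proposition 2, σ_i ↦ t_i defines its inverse. ∎

## 3. The symmetric groups

*Proof of Theorem A(i).* Let G be the presented group. In S_n, take t = (1,2) and c = (1,2,…,n). Then t_i = (i,i+1) and c_i = (i,…,n) for i ≤ n−1, and c_n = 1. So G maps onto S_n.

It suffices to show that t² = 1 in G. The relations of Theorem B then hold in G, so G is a quotient of B_n/⟨⟨σ₁²⟩⟩ = S_n.

Write s = t₂. By (1), the first relation reads

$$tst^{-1}=s^{-1}t^{-1}s.\tag{2}$$

Since t₃ centralizes t and c₃ inverts t, the group K₃ permutes {t, t⁻¹} by conjugation. Each t_j with j ≥ 3 is conjugate to t₃ in K₃, and so centralizes t. Hence u_j centralizes t for j ≥ 3, while $c_n=c_3t_3^{-1}\cdots t_{n-1}^{-1}$ inverts t. The relation ρ_n = 1 now shows that u₂ inverts t.

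Therefore u₂t₄ = st₄s⁻¹ inverts t. Equivalently, t₄ inverts s⁻¹ts. By (2), t₄ inverts tst⁻¹. Since t₄ centralizes t, it inverts s.

Conjugate (2) by t₄ and take inverses. This gives

$$tst^{-1}=sts^{-1}.\tag{3}$$

Comparing (2) and (3), we obtain $(t^{-1})^{s^2}=t$.

Put e = st⁻¹, so that s = et. Equation (3) becomes te = ete⁻¹, that is, e^t = e². Hence also e^s = e², and
$$e^4=e^{s^2}=s\,(t^{-1})^{s^2}=st=et^2.$$
So t² = e³. Conjugating by t gives e³ = e⁶. Thus t² = e³ = 1. ∎

## 4. The alternating groups

The first two relations in Theorem A(ii) force a copy of A₅ to appear. To prove this we use the classical device of equating two powers to obtain a central element, as in [CR], together with the following computation.

**Lemma 3.** *Suppose a group D is generated by a and w, with*
$$a^2=(aw)^3=(aw^4)^3=(aw^5)^4=1.$$
*Then w⁵ = 1, and so D is a quotient of A₅.*

*Proof.* Put v = awa. The two relations of exponent 3 give
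$$v=w^{-1}aw^{-1},\qquad v^4=w^{-4}aw^{-4}.$$
The first equation shows that D = ⟨v,w⟩. Substituting both into v·v⁴ = v⁴·v gives
$$w^{-1}v^{-5}w^{-4}=w^{-4}v^{-5}w^{-1}.$$
So w³ commutes with v⁵. Conjugating by a, we see that v³ commutes with w⁵.

The subgroups P = ⟨v³,w³⟩ and Q = ⟨v⁵,w⁵⟩ therefore commute. They generate D, so P is normal.

The element aw⁻¹ is conjugate to (aw)⁻¹, so (aw⁻¹)³ = 1. In D/P we have w³ = 1, so aw⁵ = aw⁻¹ has order dividing both 4 and 3. Thus a = w in D/P, and this element has order dividing both 2 and 3. Hence D = P, and w⁵ is central in D. Now
$$1=(aw^4)^3=(aw^{-1})^3w^{15}=w^{15},\qquad 1=(aw^5)^4=w^{20}.$$
So w⁵ = 1. ∎

Fix n ≥ 6 and use the notation of Theorem A(ii). For k ≤ n, let A_k act on {1,…,k}. Put
$$\gamma=\begin{cases}(3,4,\dots,n)&n\text{ odd},\\(1,2)(3,4,\dots,n)&n\text{ even}.\end{cases}$$
The permutations (1,2,3) and γ generate A_n. Under x ↦ (1,2,3) and c ↦ γ we have
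$$y\mapsto(1,2,4),\qquad z\mapsto(1,2,5),\qquad a\mapsto(1,4)(2,5),$$
$$t_i\mapsto(1,2)(i+2,i+3)\quad(1\le i\le n-3),\qquad c_{n-2}\mapsto1.$$
All three relations hold for these permutations.

**Lemma 4.** *Let G = ⟨x,c⟩ be a group in which the first two relations of Theorem A(ii) hold. Suppose that x ↦ (1,2,3), c ↦ γ defines a homomorphism π: G → A_n. Then:*

*(a) π maps E = ⟨x,y,z⟩ isomorphically onto A₅;*

*(b) every t_i is an involution, and t₁ commutes with c₃;*

*(c) K₂ normalizes ⟨x⟩, and each h ∈ K₂ centralizes or inverts x according as π(h) centralizes or inverts (1,2,3);*

*(d) if u₁ commutes with x, then u₁ = 1.*

*Proof.* (a) The second relation and the equation z = ay⁻¹ show that E = ⟨a,x⟩. So ζ = a² = x³ is central in E. Cubing the second relation gives y³ = ζ⁻². Since $x^c=y^\varepsilon$ and $x^{c^2}=z$, we obtain

$$\zeta^c=\zeta^{-2\varepsilon},\qquad z^3=\zeta^4.\tag{4}$$

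Next, $(y^\varepsilon x^\varepsilon)^c=zy=a$. Hence
$$\big((y^\varepsilon x^\varepsilon)^{-4\varepsilon}\big)^c=a^{-4\varepsilon}=\zeta^{-2\varepsilon}=\zeta^c.$$
So $(y^\varepsilon x^\varepsilon)^{-4\varepsilon}=\zeta$. Since xy and yx are conjugate in E, for either sign this gives

$$(xy)^4=\zeta^{-1}.\tag{5}$$

Work for a moment in E/⟨ζ⟩, and put w = ax. Then x = aw and a² = (aw)³ = 1, so aw⁻¹a = waw. The second relation gives
$$y=x^{axa}=aw^{-1}aw^2a=waw^3a.$$
Thus z⁻¹ = ya = waw³ is conjugate to aw⁴, and xy = aw²aw³a is conjugate to aw⁵. By (4), (5) and Lemma 3, E/⟨ζ⟩ is a quotient of A₅. Since π(E) = A₅ and π(ζ) = 1, the map π induces an isomorphism E/⟨ζ⟩ ≅ A₅.

We claim that E is perfect. Write its abelianization additively and put μ = a−x. From 2a = 3x we get
$$a=3\mu,\qquad x=2\mu,\qquad \zeta=6\mu,\qquad y=-4\mu,\qquad z=7\mu.$$
Equation (4) gives 21μ = 24μ, and (5) gives −8μ = −6μ. So μ = 0, proving the claim.

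The Schur multiplier of A₅ has order 2, so ζ² = 1. By (4), ζ^c = 1. Hence ζ = 1.

(b), (c) We have t ∈ ⟨x,y⟩ and ⟨x,y⟩^c = ⟨y,z⟩. So t₁, t₂ and x^c lie in E. Using (1), the elements
$$t^2,\qquad t_1^{\,c_3},\qquad x^{t_2},\qquad x^{c_2}=(x^c)^{t^{-1}}$$
all lie in E. By (a) they can be computed in A_n. They equal 1, t₁, x⁻¹ and $x^{\pm1}$, respectively. Every t_i is conjugate to t, and π is injective on ⟨x⟩, so (b) and (c) follow.

(d) By (c), t₃ inverts x. If u₁ commutes with x, then u₁t₃ = tt₃t⁻¹ also inverts x. Equivalently, t₃ inverts x^t, which equals y⁻¹ by (a). So t₃ inverts both x and y, and
$$t^{t_3}=(x^{-1}yx^{-1})^{t_3}=xy^{-1}x=t^{-1}=t.\qquad∎$$

*Proof of Theorem A(ii).* Let G be the presented group. It maps onto A_n, and Lemma 4 applies to it.

The element ρ_{n−2} lies in K₂ and has trivial image in A_n. By Lemma 4(c) it commutes with x. By the third relation, so does u₁. Lemma 4(d) gives u₁ = 1, and hence ρ_{n−2} = 1.

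Apply Proposition 2 with m = n−2. Together with Lemma 4, it shows that G is generated by x, t₁, …, t_{n−3}, and that
$$x^3=t_i^2=(xt_1)^3=(t_it_{i+1})^3=1,$$
$$(xt_j)^2=1\quad(j\ge2),\qquad (t_it_j)^2=1\quad(j\ge i+2).$$
These are Moore's defining relations for A_n [M; CM, §6.3]. So |G| ≤ n!/2, and G ≅ A_n. ∎

## 5. The universal central extensions

For n = 5, 6, 7, discrete presentations with two generators and two relations are known [CHRR1]. So assume n ≥ 8. The universal central extension is then the double cover Ã_n. It is generated by two elements, is perfect, and has trivial multiplier.

Write hⁱ(G,M) = dim Hⁱ(G,M). We use Lubotzky's formula [L; GKKL2, (1.1) and §3]. Let G be a finite group with minimal number of generators d. The least number of relations in a profinite presentation of G on d generators is
$$\max_{p,\,M}\left(\left\lceil\frac{h^2(G,M)-h^1(G,M)}{\dim M}\right\rceil+d-\xi_M\right).$$
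Here p ranges over the primes and M over the irreducible 𝔽_pG-modules. The number ξ_M is 0 if M is trivial and 1 otherwise.

For G = Ã_n the trivial modules contribute 2. After extending scalars, Theorem C therefore reduces to the following statement.

**Proposition 5.** *Let n ≥ 8, let F be an algebraically closed field of characteristic p > 0, and let M be a nontrivial irreducible FÃ_n-module. Then*
$$h^2(\tilde A_n,M)-h^1(\tilde A_n,M)\le\dim M.$$

### 5.1. Reduction to HNN extensions

Put χ₁ = h¹−h⁰ and χ₂ = h²−h¹+h⁰. By the long exact sequence in cohomology, both are subadditive on short exact sequences of modules.

**Lemma 6.** *Let 1 → N → Γ → G → 1 be exact, where G is finite and Γ is an HNN extension of a finite group H with associated subgroup L. Suppose that the Tate cohomology of H with coefficients in FH-modules is 4-periodic, and that every irreducible FH-module is self-dual. Then, for every finite-dimensional FG-module M,*
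$$\chi_2(G,M)\le\dim\operatorname{Hom}_G(N^{\rm ab},M)+\sum_W h^1(L,W),$$
*where W runs over the H-composition factors of M, with multiplicity.*

*Proof.* The five-term exact sequence gives
$$\chi_2(G,M)\le\dim\operatorname{Hom}_G(N^{\rm ab},M)+\chi_2(\Gamma,M).$$
The Mayer–Vietoris sequence of the HNN extension, followed by subadditivity, gives
$$\chi_2(\Gamma,M)\le\chi_2(H,M)+\chi_1(L,M)\le\sum_W\big(\chi_2(H,W)+\chi_1(L,W)\big).$$
By periodicity and self-duality,
$$H^2(H,W)\cong\hat H^{-2}(H,W)=H_1(H,W)\cong H^1(H,W)^*.$$
Hence χ₂(H,W) = h⁰(H,W) ≤ h⁰(L,W). So each summand is at most h¹(L,W). ∎

By [S], the periodicity hypothesis holds if a Sylow p-subgroup of H is generalized quaternion. It also holds if a Sylow p-subgroup is cyclic and its centralizer has index at most 2 in its normalizer.

For k = 5, 6, define the HNN extension
$$\Gamma_k=\langle\, A_k,\,c\mid g^c=g^\gamma\ \text{ for } g\in A_{k-1}\,\rangle .$$
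This makes sense because $A_{k-1}^{\gamma}\le A_k$. The group Γ_k is generated by x = (1,2,3) and c, and it satisfies the hypotheses of Lemma 4. By Theorem A(ii), the kernel N_k of π: Γ_k → A_n is the normal closure of u₁ρ_{n−2}.

### 5.2. Proof of Proposition 5 for p = 2

The centre of Ã_n acts trivially on M. Let Γ be the fibre product of Γ₆ and Ã_n over A_n. It acts on the Bass–Serre tree of Γ₆, and so is an HNN extension of H = SL(2,9) with associated subgroup L = SL(2,5). The kernel of Γ → Ã_n is N₆.

The Sylow 2-subgroups of H are generalized quaternion. Its irreducible modules in characteristic 2 factor through A₆. They are self-dual because every element of A₆ is conjugate to its inverse. So Lemma 6 applies.

In Γ₆, the elements t₁, t₂, t₃ lie in A₆, so u₁ = 1. Thus N₆ is the normal closure of ρ_{n−2}, which commutes with x by Lemma 4(c). An equivariant homomorphism N₆ → M is determined by its value at ρ_{n−2}, and this value is fixed by x. Hence
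$$\dim\operatorname{Hom}_{\tilde A_n}(N_6^{\rm ab},M)\le\dim M^x.$$

The group L is generated by the lifts of order 3 of (1,2,3) and (3,4,5), and these lifts are conjugate. A class in H¹(L,W) is represented by a cocycle vanishing on the first generator. Its value on the second generator g lies in the kernel of 1+g+g². Therefore
$$h^1(L,W)\le\dim W-\dim W^x.$$
Taking x-fixed points is exact in characteristic 2, so these bounds sum to dim M − dim M^x. Lemma 6 now gives χ₂(Ã_n,M) ≤ dim M. ∎

### 5.3. Proof of Proposition 5 for odd p

If the centre of Ã_n acts nontrivially on M, all cohomology vanishes. Otherwise H\*(Ã_n,M) = H\*(A_n,M).

We apply Lemma 6 to Γ₅ → A_n, with H = A₅ and L = A₄. The Sylow p-subgroups of A₅ satisfy the cyclic criterion above, and every element of A₅ is conjugate to its inverse.

Let q = (1,2)(n−1,n), and let M = M⁺ ⊕ M⁻ be the decomposition into its (±1)-eigenspaces. It suffices to prove the two inequalities

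$$\sum_W h^1(A_4,W)\le\dim M^+-1,\tag{6}$$

$$\dim\operatorname{Hom}_{A_n}(N_5^{\rm ab},M)\le\dim M^-+1.\tag{7}$$

*Proof of (6).* Let V be the Klein four-subgroup of A₄. Since p is odd and A₄/V is cyclic,
$$h^1(A_4,W)=h^1(A_4/V,W^V)\le\dim W^V.$$
So the sum in (6) is at most dim M^V.

Since A_n is simple, V acts nontrivially on M. The three nontrivial characters of V are conjugate under A₄, so all of them occur in M. Each involution of V thus has a fixed space strictly larger than M^V. These involutions are conjugate to q, which proves (6).

*Proof of (7).* The elements u₁, …, u_{n−5}, c_{n−2} lie in N₅ and normally generate it. For 1 ≤ i ≤ n−4, let Φ_i be the space of equivariant homomorphisms f: N₅ → M with f(u_j) = 0 for all j < i. We must bound dim Φ₁.

For f ∈ Φ_i, put G_f = Γ₅/ker f. This group satisfies the hypotheses of Lemma 4, and u₁, …, u_{i−1} are trivial in it.

Suppose first that i ≤ n−5. We make three observations.

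1. *The vector f(u_i) is fixed by A_{i+1}.* For i = 1 this group is trivial. For i ≥ 2, Lemmas 4(c) and 1(b) show that u_i ∈ K_i commutes in G_f with x, t₁, …, t_{i−2}. The images of these elements generate A_{i+1}.

2. *If f(u_i) is fixed by A_{i+2}, then f(u_i) = 0.* In this case u_i commutes in G_f with x if i = 1, and with t_{i−1} if i ≥ 2. By Lemma 4(d) or Lemma 1(c), u_i is trivial in G_f.

3. *The involution π(t_{i+2}) = (1,2)(i+4,i+5) negates f(u_i).* Indeed t_i and t_{i+2} are involutions, so t_{i+2} inverts u_i = (t_i t_{i+2})².

Thus evaluation at u_i embeds Φ_i/Φ_{i+1} in the (−1)-eigenspace of π(t_{i+2}) on
$$M^{A_{i+1}}/M^{A_{i+2}}.$$
The involution π(t_{i+2}) is conjugate to q by an even permutation of {i+3,…,n}, and such a permutation centralizes A_{i+2}. So this eigenspace has the same dimension as the (−1)-eigenspace of q on the same quotient. The spaces $M^{A_j}$ with 2 ≤ j ≤ n−3 form a q-invariant filtration of M. Summing over i gives
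$$\dim\Phi_1-\dim\Phi_{n-4}\le\dim M^-.$$

Finally, an element f ∈ Φ_{n−4} is determined by f(c_{n−2}). By Lemma 4(c) and Lemma 1(a), (b), the element c_{n−2} commutes in G_f with x, t₁, …, t_{n−4}. The images of these elements generate A_{n−1}. Hence
$$\dim\Phi_{n-4}\le\dim M^{A_{n-1}}=\dim\operatorname{Hom}_{A_n}(F^n,M)\le1,$$
because the permutation module Fⁿ has exactly one nontrivial composition factor. This proves (7), and with it Proposition 5 and Theorem C. ∎
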